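# A sharp lower bound for the modified K-energy, without symmetry assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Extremal Kähler metrics minimize the modified K-energy, a functional defined on potentials invariant under the extremal Killing field. We extend this functional to all potentials by means of a Busemann function. We prove that its excess over the minimum is bounded above and below by constant multiples of the relative entropy to the set of extremal metrics. The estimate holds in every Kähler class containing an extremal metric and has no additive constant. As an application, the weak Calabi flow converges to the extremal metric modulo automorphisms, from every initial potential.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n$. Put
$$\omega_\varphi=\omega+i\partial\bar\partial\varphi,\qquad \mathrm{Vol}=\int_X\omega^n,\qquad \mathrm{MA}(\varphi)=\omega_\varphi^n/\mathrm{Vol},\qquad \mu=\mathrm{MA}(0).$$
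Let $\mathcal H$ be the space of smooth Kähler potentials. Let $(\mathcal E^p,d_p)$ be its completion for the Finsler norm of $L^p(\mathrm{MA}(\varphi))$. The K-energy $M$ is given by $M(0)=0$ and $dM_\varphi=-(S(\varphi)-\underline S)\mathrm{MA}(\varphi)$, where $S(\varphi)=\operatorname{tr}_{\omega_\varphi}\mathrm{Ric}(\omega_\varphi)$ has mean $\underline S$. The relative entropy of probability measures is $\mathrm{Ent}(\nu\,|\,\nu')=\int\log(d\nu/d\nu')\,d\nu$, or $+\infty$ if $\nu\not\ll\nu'$.

**Throughout, $\omega$ is extremal.** Thus, with $\theta=S(0)-\underline S$, the field $Z=g^{k\bar l}\theta_{\bar l}\,\partial_k$ is holomorphic. Write $Z=V-i\xi$ with $V,\xi$ real; then $\xi$ is Killing. For $\xi$-invariant $\varphi\in\mathcal H$ put $\theta_\varphi=\theta+V\varphi$, and define $E_V$ by
$$E_V(0)=0,\qquad (dE_V)_\varphi=\theta_\varphi\,\mathrm{MA}(\varphi).$$
The *modified K-energy* of Guan, Simanca and Chen–Tian is $M+E_V$.

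### Previous results

Sano and Tipler [ST] proved by quantization that, in a polarized class, $M+E_V\ge0$ on invariant potentials. The statement is due to Chen and Tian [CT]. In any Kähler class it follows from the convexity theorem of Berman and Berndtsson [BB], who also proved that extremal metrics are unique modulo the identity component $\mathrm{Aut}_0(X)$ of the automorphism group.

The strongest lower bound I know of is *coercivity*. On potentials invariant under a maximal compact subgroup or a maximal torus of the reduced automorphism group,
$$M+E_V\ \ge\ c\,d_1(\,\cdot\,,\mathcal O)-C,$$
where $\mathcal O$ is the set of invariant extremal potentials. Moreover, all finite-energy minimizers lie in $\mathcal O$. Building on Darvas–Rubinstein [DR], this was proved by Berman–Darvas–Lu [BDL2] for constant scalar curvature (cscK) metrics, by He [He] for extremal metrics, and by Apostolov–Jubert–Lahdili [AJL] for weighted extremal metrics. Conversely, coercivity implies existence [CC, He].

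These results concern only invariant potentials when $V\neq0$. Because of the constant $C$, they also give no quantitative information near the minimum.

### New results

Let $\sigma_{t+is}=\exp(tV+s\xi)$, a holomorphic action of $\mathbb C$ on $X$. Put
$$a=\int\theta^2\,d\mu,\qquad \rho_t=\int_0^t\theta\circ\sigma_r\,dr .$$
Then $\omega_{\rho_t}=\sigma_t^*\omega$, and $\rho_t$ is a geodesic line of $d_2$-speed $\sqrt a$. For any $\varphi\in\mathcal E^2$ define
$$B(\varphi)=\sqrt a\,\lim_{T\to\infty}\big(d_2(\varphi,\rho_T)-\sqrt a\,T\big),\qquad \widetilde M=M-B. \tag{1.1}$$
If $\omega$ is cscK, then $\widetilde M=M$.

**Theorem A.**

1. *The function $B$ extends to a $d_1$-Lipschitz function on $\mathcal E^1$. The functional $\widetilde M$ depends only on $\omega_\varphi$, is invariant under $\mathrm{Aut}_0(X)$, and equals the modified K-energy on $\xi$-invariant potentials.*

2. *Let $\Gamma$ be any compact group of holomorphic isometries of $\omega$, possibly trivial. Let $G$ be the identity component of its centralizer in $\mathrm{Aut}(X)$. There is $C>0$ such that every $\Gamma$-invariant $\varphi\in\mathcal E^1$ satisfies*
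$$\boxed{\ \frac1C\,\inf_{g\in G}\mathrm{Ent}\big(\mathrm{MA}(\varphi)\,|\,g^*\mu\big)\ \le\ \widetilde M(\varphi)\ \le\ C\,\inf_{g\in G}\mathrm{Ent}\big(\mathrm{MA}(\varphi)\,|\,g^*\mu\big).\ }$$

When $\xi\in\operatorname{Lie}\Gamma$, as in [ST], this is an estimate for the classical modified K-energy. When $\Gamma$ is trivial, it covers all potentials, and $G=\mathrm{Aut}_0(X)$ need not be reductive. By uniqueness, the infimum is then taken over the volume forms of all extremal metrics in the class.

The upper bound shows that the lower bound is optimal up to the value of $C$. The constant comes from a compactness argument and is not explicit.

Let $\mathcal O\subset\mathcal H$ be the set of all potentials of the metrics $g^*\omega$, $g\in G$, and put $\delta(\varphi)=d_1(\varphi,\mathcal O)$.

**Corollary B.** *There is $c>0$ such that every $\Gamma$-invariant $\varphi\in\mathcal E^1$ satisfies*
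$$\widetilde M(\varphi)\ge c\min\{\delta(\varphi)^2,\delta(\varphi)\},\qquad \widetilde M(\varphi)\ge c\inf_{g\in G}\|\mathrm{MA}(\varphi)-g^*\mu\|_{TV}^2 .$$
*Moreover, $\widetilde M(\varphi)=0$ if and only if $\varphi\in\mathcal O$.*

This contains the minimization, regularity and coercivity statements for extremal metrics recalled above.

**Corollary C.** *Let $x_t$ be the weak Calabi flow starting from any $x_0\in\mathcal E^2$. There are $g_t\in\mathrm{Aut}_0(X)$ such that $\mathrm{Ent}(g_t^*\mathrm{MA}(x_t)\,|\,\mu)\to0$, and the mean-zero potentials of $g_t^*\omega_{x_t}$ tend to $0$ in $d_1$.*

Convergence of the weak flow in cscK classes is due to [BDL1, BDL2]. Huang and Zheng [HZ] treated smooth invariant data near an extremal metric.

To my knowledge, Theorem A(2) is new even for cscK metrics, apart from special cases. For Kähler–Einstein metrics of nonpositive scalar curvature, the lower bound is immediate from the Chen–Tian formula. On $\mathbb P^1$, the K-energy is the deficit in the logarithmic Hardy–Littlewood–Sobolev inequality, for which stability estimates are known; see [Car].

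**Method.** We follow the local-to-global scheme of Bianchi and Egnell [BE]. There are three main steps.

* Section 4 constructs a symmetrization that decreases $\widetilde M$. It uses parallel geodesic rays, as in [CC, DL], and is in the spirit of complex interpolation.
* Section 6 proves a second-order lower bound for $\widetilde M$ assuming only that the entropy is small.
* Section 7 makes the estimate global. Since $\widetilde M$ is a difference of convex functions, the usual convexity argument does not apply. We approximate $B$ by infimal convolutions of McShane and Hopf–Lax type, which are almost affine along suitable geodesics.

## 2. Background

Norms $\|\cdot\|_p$ refer to $\mu$, and $\|\cdot\|=\|\cdot\|_2$. We write $\Delta=g^{k\bar l}\partial_k\partial_{\bar l}$ and $|\partial h|^2=g^{k\bar l}h_k\overline{h_l}$. Let $E$ be the primitive of $\mathrm{MA}$ with $E(0)=0$. Put
$$J(\varphi)=\int\varphi\,d\mu-E(\varphi),\qquad I(\varphi,\psi)=\int(\varphi-\psi)(\mathrm{MA}(\psi)-\mathrm{MA}(\varphi)),\qquad I(\varphi)=I(\varphi,0).$$
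Integration by parts gives $0\le J\le I$ and $\|\partial\varphi\|^2\le nI(\varphi)$.

The Chen–Tian formula reads $M=H+P$. Here $H(\varphi)=\mathrm{Ent}(\mathrm{MA}(\varphi)\,|\,\mu)$, $P(0)=0$, and
$$dP_\varphi=\underline S\,\mathrm{MA}(\varphi)-n\,\mathrm{Ric}(\omega)\wedge\omega_\varphi^{n-1}/\mathrm{Vol}.$$
In particular $dP_0=-\theta\mu$. We use the following published facts.

**(F1)** [Da1, Da2, BBEGZ] The distance $d_1(0,\varphi)$ is comparable to $\int|\varphi|(\mu+\mathrm{MA}(\varphi))$. Every $\varphi\in\mathcal E^1$ is a decreasing limit of elements of $\mathcal H$, and decreasing convergence in $\mathcal E^1$ implies $d_1$-convergence. The latter implies $L^1$-convergence of potentials and weak convergence of Monge–Ampère measures. The functionals $E,I,J,P$ extend continuously to $\mathcal E^1$.

**(F2)** [Da1, Da2] Any two points of $\mathcal E^1$ are joined by a canonical constant-speed $d_1$-geodesic $(\chi_t)_{0\le t\le T}$. "Geodesic" always means this one. Its subsegments and the paths $\chi_t+\lambda t+c$ are geodesics, and $E$ is affine along it. It depends monotonically on its endpoints. The function $(x,\tau)\mapsto\chi_{\operatorname{Re}\tau}(x)$ is $\pi^*\omega$-psh, where $\pi$ is the projection to $X$. For smooth endpoints and $p=1,2$,
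$$\|\chi_t-\chi_{t'}\|_\infty\le\frac{|t-t'|}{T}\|\chi_T-\chi_0\|_\infty,\qquad d_p(\chi_0,\chi_T)^p=T^p\int|\dot\chi_0|^p\,\mathrm{MA}(\chi_0).$$

**(F3)** [BB, Theorem 1.1, Lemma 3.5], [BDL1, Theorems 3.2, 4.7] The functional $M=H+P$ is lower semicontinuous on $\mathcal E^1$ and convex along geodesics. Every $\varphi\in\mathcal E^1$ is a $d_1$-limit of $\varphi_k\in\mathcal H$ with $H(\varphi_k)\to H(\varphi)$. If $(\chi_t)_{0\le t\le T}$ joins $0$ to $\psi\in\mathcal H$, then $M(\psi)\ge-T\int\theta\dot\chi_0\,d\mu$.

**(F4)** [BBEGZ, Theorem 2.17], [BDL1] A $d_1$-bounded set on which $M$ is bounded above is relatively compact.

**(F5)** [Ti, Ze, BBEGZ] There is $\alpha>0$ such that $\int e^{\alpha|\varphi|}d\mu$ is uniformly bounded over $\omega$-psh functions of mean zero. If $I(\varphi)$ is also uniformly bounded, the same holds for every $\alpha>0$.

For $g\in\mathrm{Aut}_0(X)$, define $\rho_g$ by $\omega_{\rho_g}=g^*\omega$ and $E(\rho_g)=0$. Put $\varphi^g=\rho_g+\varphi\circ g$. This is a right action that preserves $d_p$, $E$ and geodesics [DR]. We have $\rho_{\sigma_t}=\rho_t$, and
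$$M(\varphi^g)=M(\varphi)+M(\rho_g),\qquad M(\rho_t)=-at. \tag{2.1}$$
The infimum in Theorem A is
$$H_G(\varphi):=\inf_{g\in G}H(\varphi^g).$$

The closure of $\{\sigma_{is}\}$ is a compact torus $\mathbb T$. By averaging in (F1), smooth $\xi$-invariant potentials are dense among the $\xi$-invariant elements of $\mathcal E^1$. For such smooth $\varphi$, the distribution of the moment map $\theta_\varphi$ under $\mathrm{MA}(\varphi)$ is independent of $\varphi$. Indeed, the variation of $\int F(\theta_\varphi)\mathrm{MA}(\varphi)$ vanishes by integration by parts.

## 3. The Busemann function

We first express $B$ through $d_1$. Let $R>\|\theta\|_\infty$. For $T>0$ and $\varphi,\psi\in\mathcal E^1$ set
$$A_T(\varphi,\psi)=\frac12\int_{-R}^Rd_1(\varphi+\lambda T,\psi)\,d\lambda+\frac{a-R^2}{2}\,T .$$
The corresponding Lagrangian is the convex function
$$L(x)=\frac12\int_{-R}^R|x-\lambda|\,d\lambda+\frac{a-R^2}2,$$
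which equals $(x^2+a)/2$ for $|x|\le R$.

The function $A_T$ is symmetric and $R$-Lipschitz in each variable. It is unchanged when the same automorphism or additive constant is applied to both variables. The triangle inequality for $d_1$ gives
$$A_{T+T'}(\varphi,\chi)\le A_T(\varphi,\psi)+A_{T'}(\psi,\chi),\qquad |A_T-Rd_1|\le R^2T. \tag{3.1}$$
By (F2), along a geodesic,
$$A_{t'-t}(\chi_t,\chi_{t'})=\frac{t'-t}{T}A_T(\chi_0,\chi_T)\qquad(0\le t<t'\le T). \tag{3.2}$$
For a smooth path in $\mathcal H$, computing the lengths of the paths $\chi_t+\lambda(T-t)$ gives
$$A_T(\chi_0,\chi_T)\le\int_0^T\!\!\int L(\dot\chi_t)\,\mathrm{MA}(\chi_t)\,dt. \tag{3.3}$$
For a geodesic with smooth endpoints, (F2) gives
$$A_T(\chi_0,\chi_T)=T\int L(\dot\chi_0)\,\mathrm{MA}(\chi_0). \tag{3.4}$$

In particular $A_T(\rho_t,\rho_{t+T})=aT$. Hence $A_T(\varphi,\rho_{\pm T})-aT$ is nonincreasing in $T$ and bounded below by $-Rd_1(\varphi,0)$. Denote its limit by $B^\pm(\varphi)$.

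For $\varphi\in\mathcal H$ and large $T$, the geodesic from $\varphi$ to $\rho_T$ has $|\dot\chi_0|\le R$. Therefore
$$B^+(\varphi)=\lim_{T\to\infty}\frac{d_2(\varphi,\rho_T)^2-aT^2}{2T}=B(\varphi). \tag{3.5}$$
By continuity this holds on $\mathcal E^2$. Thus $B^+$ is the continuous extension of $B$ to $\mathcal E^1$, and we denote it by $B$. It is independent of $R$, so it is $\|\theta\|_\infty$-Lipschitz. **From now on, $R=\|\theta\|_\infty+1$.**

**Lemma 3.1.**

(a) $B(\varphi)\le A_T(\varphi,\psi)+B(\psi)$ for all $\varphi,\psi\in\mathcal E^1$ and $T>0$.

(b) $B+B^-\ge0$ and $M+B^-\ge0$ on $\mathcal E^1$.

(c) On $\xi$-invariant potentials, $B=-B^-=-E_V$. In particular $E_V$ extends continuously to the $\xi$-invariant part of $\mathcal E^1$, and $\widetilde M\geq0$ there.

*Proof.* (a) For large $r$, (3.4) gives $A_r(\rho_t,\rho_{t+T+r})=a(T+r)+aT^2/2r$. By (3.1),
$$A_{T+t+r}(\varphi,\rho_{T+t+r})-a(T+t+r)\le A_T(\varphi,\psi)+A_t(\psi,\rho_t)-at+\frac{aT^2}{2r}.$$
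Let $r\to\infty$ and then $t\to\infty$.

(b) The first inequality follows from
$$A_T(\rho_{-T},\varphi)+A_T(\varphi,\rho_T)\ge A_{2T}(\rho_{-T},\rho_T)=2aT.$$
Convexity of $L$ gives $\theta x\le L(x)+(\theta^2-a)/2$ for all real $x$. So (F3) and (3.4) give $M(\psi)+A_T(0,\psi)\ge0$, first on $\mathcal H$ and then on $\mathcal E^1$. Taking $\psi=\varphi^{\sigma_T}$, we get $M(\varphi)-aT+A_T(\rho_{-T},\varphi)\ge0$. Let $T\to\infty$.

(c) Let $\varphi_0,\varphi_1\in\mathcal H$ be $\xi$-invariant, and let $\varphi_s$ be their affine interpolation. The path $\chi_t=(\varphi_{t/T})^{\sigma_t}$ has
$$\dot\chi_t=\Big(\theta_{\varphi_{t/T}}+\frac{\varphi_1-\varphi_0}{T}\Big)\circ\sigma_t .$$
The distribution of $\theta_{\varphi_s}$ is constant, so (3.3) yields
$$A_T(\varphi_0,\varphi_1^{\sigma_T})\le aT+E_V(\varphi_1)-E_V(\varphi_0)+O(1/T).$$
Taking $(\varphi_0,\varphi_1)=(\varphi,0)$ and $(0,\varphi)$ gives $B\le-E_V$ and $B^-\le E_V$. By (b), both are equalities. The remaining claims follow by density and (b). ∎

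## 4. Symmetrization

The space $L^2(X,\mathbb C)$ is the orthogonal sum of the eigenspaces $\{\xi h=i\nu h\}$, for countably many $\nu\in\mathbb R$. The same holds in Sobolev spaces, and the eigenspaces are orthogonal for every continuous $\mathbb T$-invariant Hermitian form. Let $\Lambda$ act on each eigenspace as $|\nu|$. Then
$$e^{-r\Lambda}h=\frac1\pi\int_{\mathbb R}\frac{r}{r^2+s^2}\;h\circ\sigma_{-is}\,ds .$$
As $r\to\infty$, this converges in $L^2$ to the $\mathbb T$-average $\Pi h$.

**Proposition 4.1.** *For each $\varphi\in\mathcal H$ there are uniformly bounded $\omega$-psh functions $\psi_t$, $t\ge0$, with $\psi_0=\varphi$, such that:*

(i) *$\Psi(x,t+is)=\psi_t(\sigma_{-is}x)$ is $\pi^*\omega$-psh on $X\times\{t>0\}$, and $\psi_t\to\varphi$ uniformly as $t\to0$;*

(ii) *$\psi_{t+r}\le e^{-r\Lambda}\psi_t$ and $E(\psi_t)=E(\varphi)$;*

(iii) *as $t\to\infty$, $\psi_t$ converges in $d_1$ to a $\xi$-invariant potential $\varphi^\sharp$ satisfying*
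$$E(\varphi^\sharp)=E(\varphi),\qquad M(\varphi^\sharp)\le M(\varphi),\qquad B(\varphi^\sharp)\ge B(\varphi).$$

*Proof.* Let $c=\|\varphi\|_\infty$, and let $(\chi^T_t)_{0\le t\le T}$ be the geodesic from $\varphi$ to $\rho_T+c$. Comparison with the geodesics $\rho_t\pm c$ gives $|\chi_t^T-\rho_t|\le c$. In particular $\chi_T^{T'}\le\chi_T^T$ for $T'>T$. By comparison again, $\chi_t^T$ decreases with $T$. Denote its limit by $\varphi_t$.

We have $A_T(\varphi,\rho_T+c)=aT+O(1)$. Passing to the limit in (F2), (F3) and (3.2) therefore gives
$$\|\varphi_t-\varphi_{t'}\|_\infty\le\|\theta\|_\infty|t-t'|,\qquad E(\varphi_t)=E(\varphi),$$
$$M(\varphi_t)\le M(\varphi)+M(\rho_t),\qquad A_t(\varphi,\varphi_t)=at.$$
Set $\psi_t=\varphi_t^{\sigma_{-t}}=(\varphi_t-\rho_t)\circ\sigma_{-t}$. Then $|\psi_t|\le c$, $E(\psi_t)=E(\varphi)$ and $M(\psi_t)\le M(\varphi)$. Also
$$A_{t+T}(\varphi,\rho_{t+T})\le at+A_T(\varphi_t,\rho_{t+T})=at+A_T(\psi_t,\rho_T),$$
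so $B(\varphi)\le B(\psi_t)$.

The pullback of $\omega$ under $(x,\tau)\mapsto\sigma_\tau x$ is $\pi^*\omega+i\partial\bar\partial\rho_{\operatorname{Re}\tau}$, because $\iota_Z\omega=i\bar\partial\theta$. The function $\varphi_{\operatorname{Re}\tau}-\rho_{\operatorname{Re}\tau}$ is psh with respect to this form. Pulling back by the biholomorphism $(x,\tau)\mapsto(\sigma_{-\tau}x,\tau)$ shows that $\Psi$ is $\pi^*\omega$-psh. Uniform convergence at $t=0$ follows from the Lipschitz bound. This proves (i).

Each $\Psi(x,\cdot)$ is bounded and subharmonic. On the half-plane $\{\operatorname{Re}\tau>t\}$ it is therefore at most the Poisson integral of its boundary values. This proves (ii).

By (ii), $m(t)=\int\psi_t\,d\mu$ decreases to a finite limit, and
$$\|e^{-r\Lambda}\psi_t-\psi_{t+r}\|_1=m(t)-m(t+r).$$
By (F4), the family $(\psi_t)$ is relatively compact. If $\chi$ is any limit point at infinity, then
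$$\|\Pi\psi_t-\chi\|_1\le m(t)-m(\infty)\qquad\text{for all }t.$$
Thus $\chi=\lim_t\Pi\psi_t$ in $L^1$. So the limit point is unique and $\xi$-invariant. Now (iii) follows from the continuity of $E$ and $B$ and the lower semicontinuity of $M$. ∎

**Proof of Theorem A(1).** For $\varphi\in\mathcal H$, Proposition 4.1 and Lemma 3.1(c) give $\widetilde M(\varphi)\ge\widetilde M(\varphi^\sharp)\ge0$. By (F3),
$$\widetilde M\ge0\quad\text{on }\mathcal E^1. \tag{4.1}$$
For $g\in\mathrm{Aut}_0(X)$ and $c\in\mathbb R$, Lemma 3.1(a), (4.1) and (2.1) give
$$B(\varphi^g+c)\le A_T(\varphi^g+c,\rho_T^g+c)+M(\rho_T^g+c)=A_T(\varphi,\rho_T)-aT+M(\rho_g).$$
Letting $T\to\infty$ gives $\widetilde M(\varphi^g+c)\ge\widetilde M(\varphi)$. Applying this to $(g^{-1},-c)$ gives equality. The other assertions were proved in Section 3. ∎

In particular, $B=M$ on $\mathcal O$.

Next put $\widehat B(\varphi)=B(\varphi)+\int\theta\varphi\,d\mu$ and $w=R-\theta>0$. On $\xi$-invariant potentials define
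$$W(\chi)=\int w\chi\,d\mu-RE(\chi)+E_V(\chi).$$
This functional is $d_1$-continuous, and $W(0)=0$, $dW_0=0$. Its second derivative at a smooth $\chi$, in an invariant affine direction $\eta$, is
$$\int(R-\theta_\chi)\,|\partial\eta|^2_{\omega_\chi}\,\mathrm{MA}(\chi)\ge0. \tag{4.2}$$
So $W$ is convex along affine segments, and $W\ge0$. Since $E(\varphi^\sharp)=E(\varphi)$, the inequality $B(\varphi)\le-E_V(\varphi^\sharp)$ can be rewritten as
$$\widehat B(\varphi)\le RJ(\varphi)-\int w(\varphi-\varphi^\sharp)\,d\mu-W(\varphi^\sharp). \tag{4.3}$$

**Lemma 4.2.** $|\widehat B|\le RJ$ *on* $\mathcal E^1$.

*Proof.* By density we may take $\varphi\in\mathcal H$. The integral in (4.3) is nonnegative, by Proposition 4.1(ii) and the invariance of $w$. Hence $\widehat B\le RJ$.

The proofs of Proposition 4.1 and (4.3) remain valid when $(\theta,V,\xi,\rho_t,B)$ is replaced by $(-\theta,-V,-\xi,\rho_{-t},B^-)$. Indeed, they use only that $M(\rho_t)$ is linear in $t$, and not the sign of its slope. This gives $B^-(\varphi)-\int\theta\varphi\,d\mu\le RJ(\varphi)$. Now use $B\ge-B^-$. ∎

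## 5. Energy and entropy

Put $\widehat P(\varphi)=P(\varphi)+\int\theta\varphi\,d\mu$, so that
$$\widetilde M=H+\widehat P-\widehat B. \tag{5.1}$$
Both $J$ and $\widehat P$ vanish at $0$, together with their first derivatives.

**Lemma 5.1.** *Let $\mathcal F$ be $J$ or $\widehat P$. If $\varphi,\psi\in\mathcal H$ and $\omega_\psi\ge\omega/2$, then*
$$|\mathcal F(\varphi)-\mathcal F(\psi)-d\mathcal F_\psi(\varphi-\psi)|\le C\,I(\varphi,\psi).$$

*Proof.* Put $\eta=\varphi-\psi$, $\omega_s=(1-s)\omega_\psi+s\omega_\varphi$ and $\beta=i\partial\eta\wedge\bar\partial\eta/\mathrm{Vol}$. Along $\psi+s\eta$ we have
$$J''(s)=n\int\beta\wedge\omega_s^{n-1},\qquad \widehat P''(s)=-\underline S\,J''(s)+n(n-1)\int\beta\wedge\mathrm{Ric}(\omega)\wedge\omega_s^{n-2}.$$
Since $\pm(1-s)\mathrm{Ric}(\omega)\le C\omega_s$, it follows that $(1-s)|\mathcal F''(s)|\le CJ''(s)$. Apply Taylor's formula and use $\int_0^1J''(s)\,ds=I(\varphi,\psi)$. ∎

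The same computation gives the Hessians at $0$. Writing $\mathcal R(h)=\int \mathrm{Ric}^{k\bar l}h_{\bar l}\,\bar h_k\,d\mu$, they are
$$J''(u,u)=\|\partial u\|^2,\qquad \widehat P''(u,u)=\int\theta|\partial u|^2d\mu-\mathcal R(u). \tag{5.2}$$
Lemmas 4.2 and 5.1 also give
$$H-CI\le\widetilde M\le H+CI\quad\text{on }\mathcal E^1. \tag{5.3}$$

Set $q=2+2/n$, so that the embedding $W^{1,2}\subset L^q$ is compact. For $f\ge0$ and $b\in\mathbb R$, Young's inequality says
$$b(f-1)\le(f\log f-f+1)+(e^b-1-b). \tag{5.4}$$
Suppose $\mathrm{MA}(\varphi)=f\mu$, and let $\eta$ be a bounded function. Take $b=\pm\gamma\eta$ with $\gamma>0$, and use $e^b-1-b\le b^2e^{|b|}$. Hölder's inequality gives
$$\Big|\int\eta(f-1)\,d\mu\Big|\le\frac{H(\varphi)}\gamma+\gamma\,\|e^{\gamma|\eta|}\|_{n+1}\,\|\eta\|_q^2. \tag{5.5}$$

**Lemma 5.2.** *On $\mathcal E^1$ we have $I\le CH$. If $\int\varphi\,d\mu=0$, then*
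$$d_1(0,\varphi)\le C\big(\sqrt{H(\varphi)}+H(\varphi)\big).$$

*Proof.* By (F3), we may assume that $\varphi$ is smooth with mean zero. The Sobolev–Poincaré inequality gives $\|\varphi\|_q^2\le CI(\varphi)$. For $\gamma\le\alpha/(n+1)$, inequality (5.5) with $\eta=\varphi$ and (F5) give
$$I(\varphi)\le H(\varphi)/\gamma+C\gamma I(\varphi).$$
Fixing $\gamma$ small proves the first claim. Then (5.5) with $\eta=|\varphi|$ gives
$$\int|\varphi|(1+f)\,d\mu=2\|\varphi\|_1+\int|\varphi|(f-1)\,d\mu\le C(\sqrt H+H).$$
Conclude by (F1). ∎

By (5.3) and Lemma 5.2, $\widetilde M\le CH$. Since $\widetilde M$ is $G$-invariant, **the upper bound in Theorem A(2) follows.** Taking infima over $G$ and over additive constants, we also obtain
$$H_G\le\widetilde M+C_1\delta,\qquad \delta\le C\big(\sqrt{H_G}+H_G\big). \tag{5.6}$$

## 6. The local estimate

### The quadratic form

For real $u\in W^{2,2}$, write $u=u_0+u_++u_-$ for its components with $\nu=0$, $\nu>0$ and $\nu<0$. Then $u_-=\overline{u_+}$. Define
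$$Q(u)=\|\Delta u\|^2-\mathcal R(u)-\langle\Lambda u,u\rangle .$$
For complex $h$, the Bochner formula says
$$N(h):=\|\bar\partial\nabla^{1,0}h\|^2=\|\Delta h\|^2-\mathcal R(h).$$
Integrating by parts, and using the Bianchi identity $\nabla_{\bar l}\mathrm{Ric}^{k\bar l}=Z^k$, we find
$$N(\bar h)-N(h)=\int(Zh-\bar Zh)\,\bar h\,d\mu=\int\theta\big(|\partial\bar h|^2-|\partial h|^2\big)d\mu .$$
The first equality is the identity behind Calabi's structure theorem [Cal]. Since $Z-\bar Z=-2i\xi$, taking $h=u_+$ gives
$$N(u_-)-N(u_+)=\langle\Lambda u,u\rangle=\int\theta\big(|\partial u_-|^2-|\partial u_+|^2\big)d\mu. \tag{6.1}$$
Consequently
$$Q(u)=N(u_0)+2N(u_+)\ge0. \tag{6.2}$$

### Sequences of small entropy

**Proposition 6.1.** *Let $\varphi_j\in\mathcal E^1$ satisfy $H(\varphi_j)=\varepsilon_j^2$ with $0<\varepsilon_j\to0$. Write $\mathrm{MA}(\varphi_j)=f_j\mu$ and $h_j=(f_j-1)/\varepsilon_j$. Along a subsequence, $h_j\mu\to(\Delta u)\mu$ weakly, for some real $u\in W^{2,2}$ of mean zero with $\|\Delta u\|^2\le2$. Moreover,*
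$$\liminf_j\frac{\widetilde M(\varphi_j)}{\varepsilon_j^2}\ \ge\ \Big(1-\frac12\|\Delta u\|^2\Big)+\frac12Q(u).$$

*Proof.* By Pinsker's inequality, $h_j$ is bounded in $L^1$. Fix a dense sequence in $C^0(X)$. By (F3), we can replace $\varphi_j$ by a smooth potential while changing each of the following by at most $\varepsilon_j^3$: the value of $H$, the value of $\widetilde M$, and the Monge–Ampère integrals of the first $j$ functions of that sequence. This does not affect the statement. So assume $\varphi_j\in\mathcal H$ and $\int\varphi_j\,d\mu=0$.

*Step 1: weak limits.* By Lemma 5.2, $u_j=\varphi_j/\varepsilon_j$ is bounded in $W^{1,2}$. Along a subsequence, $u_j\to u$ in $L^q$, with $u\in W^{1,2}$.

Since $(\sqrt f-1)^2\le f\log f-f+1$, the functions $k_j=(\sqrt{f_j}-1)/\varepsilon_j$ are bounded in $L^2$. As $h_j=2k_j+\varepsilon_jk_j^2$, a subsequence of $h_j\mu$ converges weakly to $h\mu$ with $h\in L^2$. For smooth $v$, inequality (5.4) with $b=\varepsilon_jv$ gives in the limit $\int vh\,d\mu\le1+\|v\|^2/2$. Hence $\|h\|^2\le2$.

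*Step 2: $h=\Delta u$.* Fix $\gamma>0$ and a smooth $v$, and apply (5.5) to $\eta=\varphi_j-\varepsilon_jv$. The second part of (F5) gives a constant $C_\gamma$, independent of $v$, such that
$$\limsup_j\Big|\int(u_j-v)h_j\,d\mu\Big|\le\frac1\gamma+C_\gamma\|u-v\|_q^2 .$$
Letting $v\to u$ in $L^q$ and then $\gamma\to\infty$ shows that $\int u_jh_j\,d\mu\to\int uh\,d\mu$. Since $\mathrm{MA}(\varepsilon v)=(1+\varepsilon\Delta v+O(\varepsilon^2))\mu$, it follows that
$$0\le\lim_j\frac{I(\varphi_j,\varepsilon_jv)}{\varepsilon_j^2}=-\operatorname{Re}\langle\partial(u-v),\partial v\rangle-\int(u-v)h\,d\mu .$$

We now use Minty's monotonicity trick. By density, the right side is nonnegative for all $v\in W^{1,2}$. Take $v=u-r\eta$ with $\eta$ smooth, and let $r\to0$ from both sides. This gives $\Delta u=h$ weakly. Thus $u\in W^{2,2}$, and for every smooth $v$,
$$\lim_j\varepsilon_j^{-2}I(\varphi_j,\varepsilon_jv)=\|\partial(u-v)\|^2. \tag{6.3}$$

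*Step 3: the terms $J$ and $\widehat P$.* Let $\mathcal F$ be either functional, with Hessian $\mathcal F''$ at $0$. For fixed smooth $v$,
$$\mathcal F(\varepsilon v)=\tfrac12\varepsilon^2\mathcal F''(v,v)+O(\varepsilon^3),\qquad d\mathcal F_{\varepsilon v}(\eta)=\varepsilon\mathcal F''(v,\eta)+O(\varepsilon^2\|\eta\|_1). \tag{6.4}$$
Here $\mathcal F''(v,\cdot)$ is integration against a smooth function. Lemma 5.1 and (6.3) give
$$\limsup_j\Big|\varepsilon_j^{-2}\mathcal F(\varphi_j)-\tfrac12\mathcal F''(v,v)-\mathcal F''(v,u-v)\Big|\le C\|\partial(u-v)\|^2.$$
Letting $v\to u$ in $W^{1,2}$, we conclude from (5.2) that
$$\frac{J(\varphi_j)}{\varepsilon_j^2}\to\frac12\|\partial u\|^2,\qquad \frac{\widehat P(\varphi_j)}{\varepsilon_j^2}\to\frac12\int\theta|\partial u|^2d\mu-\frac12\mathcal R(u). \tag{6.5}$$

*Step 4: the last term of (4.3).* Let $\psi_{j,t}$, $\Psi_j$ and $\varphi_j^\sharp$ be given by Proposition 4.1. By part (ii) of that proposition, uniformly in $t$,
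$$\|e^{-t\Lambda}\varphi_j-\psi_{j,t}\|_1=\int(\varphi_j-\psi_{j,t})\,d\mu=J(\varphi_j)-J(\psi_{j,t})\le C\varepsilon_j^2. \tag{6.6}$$
Hence $\varphi_j^\sharp/\varepsilon_j\to u_0$ in $L^1$. For smooth $\xi$-invariant $v$ and large $j$, convexity and continuity of $W$ give
$$W(\varphi_j^\sharp)\ge W(\varepsilon_jv)+dW_{\varepsilon_jv}(\varphi_j^\sharp-\varepsilon_jv).$$
The expansions (6.4) also hold for $W$. Divide by $\varepsilon_j^2$, let $j\to\infty$, and then let $v\to u_0$ in $W^{1,2}$. By (4.2),
$$\liminf_j\varepsilon_j^{-2}W(\varphi_j^\sharp)\ge\frac12\int w|\partial u_0|^2d\mu. \tag{6.7}$$

*Step 5: the middle term of (4.3).* We claim that
$$\liminf_j\varepsilon_j^{-2}\int w(\varphi_j-\varphi_j^\sharp)\,d\mu\ge\int w|\partial u_-|^2d\mu. \tag{6.8}$$
Write $\tau=t+is$. By (6.6), $\Psi_j/\varepsilon_j$ converges in $L^1_{\rm loc}(X\times\{t>0\})$ to
$$U(\cdot,\tau)=(e^{-t\Lambda}u)\circ\sigma_{-is}=u_0+e^{-\tau\Lambda}u_++e^{-\bar\tau\Lambda}u_- .$$
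The function $F_j(t)=\int w\,\Psi_j(\cdot,t+is)\,d\mu$ is independent of $s$ and subharmonic in $\tau$, hence convex in $t$. It is also bounded, and continuous at $0$. Therefore its second derivative, a positive measure, satisfies
$$\int_0^\infty t\,F_j''(dt)=F_j(0)-F_j(\infty)=\int w(\varphi_j-\varphi_j^\sharp)\,d\mu .$$

Let $Y$ be a smooth $(1,0)$-vector field on $X\times\{t>0\}$ tangent to $X$. Evaluate the positive current $\pi^*\omega+i\partial\bar\partial\Psi_j$ on $\partial_\tau+\varepsilon_jY$. This gives the inequality of distributions
$$\varepsilon_j^{-2}(\Psi_j)_{\tau\bar\tau}\ge-2\operatorname{Re}\big(Y^k(\Psi_j/\varepsilon_j)_{k\bar\tau}\big)-|Y|^2-(\Psi_j)_{k\bar l}Y^k\overline{Y^l}.$$
Choose $\zeta\in C_c^\infty(0,\infty)$ with $0\le\zeta\le1$, and $\beta\in C_c^\infty(\mathbb R)$ with $\beta\ge0$ and $\int\beta=1$. Test the inequality against
$$dm=4t\,\zeta(t)\beta(s)\,w\,d\mu\,dt\,ds.$$
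The left side becomes $\varepsilon_j^{-2}\int t\zeta\,F_j''(dt)$. The last term on the right tends to zero, because $\Psi_j\to0$ in $L^1_{\rm loc}$. So the left side of (6.8) is at least
$$\int\big(-2\operatorname{Re}(Y^kU_{k\bar\tau})-|Y|^2\big)\,dm.$$
The supremum of this expression over $Y$ is $\int|\partial_XU_{\bar\tau}|^2dm$.

Decompose $u_-=\sum_{\nu<0}u^{(\nu)}$ into eigenfunctions. Since $U_{\bar\tau}=-\Lambda e^{-\bar\tau\Lambda}u_-$, orthogonality gives
$$\int|\partial_XU_{\bar\tau}|^2dm=\sum_{\nu<0}\Big(\int_0^\infty4t\,\zeta(t)\,\nu^2e^{-2|\nu|t}dt\Big)\int w|\partial u^{(\nu)}|^2d\mu .$$
As $\zeta$ increases to $1$, each integral in $t$ increases to $1$. This proves (6.8).

*Step 6: conclusion.* Insert (6.5), (6.7) and (6.8) into (4.3). Use $w=R-\theta$ and $\|\partial u\|^2=\|\partial u_0\|^2+2\|\partial u_-\|^2$, and then (6.1):
$$\limsup_j\frac{\widehat B(\varphi_j)}{\varepsilon_j^2}\le\int\theta\Big(|\partial u_-|^2+\frac12|\partial u_0|^2\Big)d\mu=\frac12\int\theta|\partial u|^2d\mu+\frac12\langle\Lambda u,u\rangle .$$
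By (5.1) and (6.5),
$$\liminf_j\varepsilon_j^{-2}\widetilde M(\varphi_j)\ge1-\tfrac12\mathcal R(u)-\tfrac12\langle\Lambda u,u\rangle,$$
which is the assertion. ∎

The group $\Gamma$ preserves $\theta$ and $Z$, so $\sigma_\tau\in G$ for all $\tau$. The set of $\Gamma$-invariant potentials is closed, is preserved by $G$, and contains the geodesic between any two of its points.

**Proposition 6.2.** *There are $c,\delta_0>0$ such that $\widetilde M(\varphi)\ge cH_G(\varphi)$ for all $\Gamma$-invariant $\varphi\in\mathcal E^1$ with $\delta(\varphi)\le\delta_0$.*

*Proof.* We first prove the inequality when $H_G(\varphi)\le\eta_0$, for some $\eta_0>0$. Suppose this fails. By (4.1) and $G$-invariance, there are $\Gamma$-invariant $\varphi_j$ with
$$0<\varepsilon_j^2:=H(\varphi_j)\le2H_G(\varphi_j),\qquad \varepsilon_j\to0,\qquad \widetilde M(\varphi_j)=o(\varepsilon_j^2).$$
Proposition 6.1 provides a limit $u$, which is $\Gamma$-invariant. Both terms in its lower bound are nonnegative. Hence $\|\Delta u\|^2=2$ and $Q(u)=0$.

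By (6.2), the field $\nabla^{1,0}(u_0+2u_+)$ is holomorphic. By elliptic regularity, $u=\operatorname{Re}(u_0+2u_+)$ is smooth. The real part $Y$ of this field is $\Gamma$-invariant and satisfies $\mathcal L_Y\omega=i\partial\bar\partial u$. So $g_j=\exp(\varepsilon_jY)$ lies in $G$, and
$$g_j^*\mu=\ell_j\mu,\qquad \ell_j=1+\varepsilon_j\Delta u+O(\varepsilon_j^2)\ \text{ uniformly}.$$
Since $\int\ell_j\,d\mu=1$, we have $\int\log\ell_j\,d\mu=-\frac12\varepsilon_j^2\|\Delta u\|^2+O(\varepsilon_j^3)$. Therefore
$$\begin{aligned}\mathrm{Ent}(f_j\mu\,|\,g_j^*\mu)&=\varepsilon_j^2-\int(f_j-1)\log\ell_j\,d\mu-\int\log\ell_j\,d\mu\\&=\varepsilon_j^2\Big(1-\|\Delta u\|^2+\tfrac12\|\Delta u\|^2+o(1)\Big)=o(\varepsilon_j^2).\end{aligned}$$
This contradicts $H_G(\varphi_j)\ge\varepsilon_j^2/2$.

Now put $\delta_0=\eta_0/(2C_1)$. If $\delta(\varphi)\le\delta_0$ and $H_G(\varphi)>\eta_0$, then (5.6) gives $\widetilde M(\varphi)\ge H_G(\varphi)/2$. ∎

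## 7. The global estimate

In this section all potentials are $\Gamma$-invariant. Let $\Sigma=\{\delta=\delta_0\}$. By Proposition 6.2 and (5.6), there is $c_0>0$ such that
$$\widetilde M\ge2c_0\quad\text{on }\Sigma. \tag{7.1}$$
For $\kappa>0$ define
$$B_\kappa(\varphi)=\inf\big\{A_T(\varphi,\psi)+\kappa T+M(\psi)\ :\ T>0,\ \psi\in\mathcal O\big\}.$$

Since $M=B$ on $\mathcal O$, Lemma 3.1(a) gives $B_\kappa\ge B$. Equality holds on $\mathcal O$, as one sees by taking $\psi=\varphi$ and $T\to0$. Both functions are $R$-Lipschitz, so
$$0\le B_\kappa-B\le2R\delta. \tag{7.2}$$
Taking $\psi=\rho_T$ shows that $B_\kappa$ decreases pointwise to $B$ as $\kappa\downarrow0$. By (2.1), $M-B_\kappa$ is invariant under $G$ and under adding constants.

**Lemma 7.1.** *There is $\kappa>0$ such that $M-B_\kappa\ge c_0$ on $\Sigma$.*

*Proof.* Otherwise there are $\varphi_j\in\Sigma$ with $(M-B_{1/j})(\varphi_j)<c_0$. By invariance we may assume $d_1(0,\varphi_j)\le2\delta_0$. Then $M(\varphi_j)$ is bounded above, by (7.2). By (F4), a subsequence converges to some $\varphi\in\Sigma$. For each fixed $\kappa$,
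$$(M-B_\kappa)(\varphi)\le\liminf_j(M-B_\kappa)(\varphi_j)\le\liminf_j(M-B_{1/j})(\varphi_j)\le c_0.$$
Letting $\kappa\to0$ contradicts (7.1). ∎

**Proof of the lower bound in Theorem A(2).** Fix $\kappa$ as in Lemma 7.1. By Proposition 6.2, we may assume that $\delta(\varphi)>\delta_0$ and $M(\varphi)<\infty$. Choose $T>0$ and $\psi\in\mathcal O$ such that $K=A_T(\varphi,\psi)+\kappa T$ satisfies
$$M(\psi)+K\le B_\kappa(\varphi)+c_0/2.$$
By continuity of $\delta$, the geodesic from $\psi$ to $\varphi$ meets $\Sigma$ at a point $\chi$, after a fraction $s\in(0,1)$ of its length. By (3.1) and (3.2), $B_\kappa(\varphi)\le(1-s)K+B_\kappa(\chi)$. Hence
$$M(\psi)+sK\le B_\kappa(\chi)+c_0/2. \tag{7.3}$$
Lemma 7.1, convexity of $M$, (7.3) and the inequality $M(\psi)+K\ge B(\varphi)$ now give
$$c_0\le M(\chi)-B_\kappa(\chi)\le s\big(M(\varphi)-M(\psi)-K\big)+\frac{c_0}2\le s\widetilde M(\varphi)+\frac{c_0}2. \tag{7.4}$$

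It remains to bound $s$ from above. Put $C_2=2R\delta_0+c_0/2$. By (3.2), (7.2) and (7.3),
$$\big[A_{sT}(\chi,\psi)+B(\psi)-B(\chi)\big]+\kappa sT\le C_2 .$$
The bracket is nonnegative by Lemma 3.1(a), so $sT\le C_2/\kappa$. Since $B$ is $(R-1)$-Lipschitz, (3.1) shows that the bracket is also at least $d_1(\chi,\psi)-R^2sT$. Thus
$$s\,\delta(\varphi)\le s\,d_1(\varphi,\psi)=d_1(\chi,\psi)\le C_2(1+R^2/\kappa).$$
Together with (7.4), this gives $\delta(\varphi)\le C\widetilde M(\varphi)$. By (5.6), $H_G(\varphi)\le C'\widetilde M(\varphi)$. ∎

## 8. Proofs of the corollaries

**Proof of Corollary B.** The inequalities follow from Theorem A, (5.6) and Pinsker's inequality. For the equality case it remains to show that $\mathcal O$ is closed in $\mathcal E^1$.

Suppose that $\rho_{g_k}+c_k$ converges in $d_1$, with $g_k\in G$. Then $c_k=E(\rho_{g_k}+c_k)$ converges, and $I(\rho_{g_k})=I(\rho_{g_k^{-1}})$ is bounded. Let $v_k$ be the mean-zero potential of $g_k^*\omega$, and put $e_k=\operatorname{tr}_\omega g_k^*\omega=n+\Delta v_k$.

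The Chern–Lu inequality for $g_k:(X,\omega)\to(X,\omega)$ gives $\Delta\log e_k\ge-b-be_k$, with $b>0$ depending only on $\omega$. Thus $\log e_k+bv_k$ has Laplacian at least $-b(n+1)$. Its mean is at most $\log n$, by Jensen's inequality. Green's formula gives
$$0<n+\Delta v_k\le Ce^{-bv_k}.$$
By (F5), the right side is bounded in every $L^p$ with $p<\infty$. Elliptic estimates then bound $v_k$ uniformly, so $e_k$ is uniformly bounded.

Hence the maps $g_k$ are uniformly Lipschitz, and by the same argument so are their inverses. A subsequence converges uniformly, hence smoothly, to an automorphism. This automorphism lies in the closed subgroup $G$, so the limit potential lies in $\mathcal O$. ∎

**Proof of Corollary C.** The weak Calabi flow is the gradient flow of $M$ on the complete CAT(0) space $(\mathcal E^2,d_2)$. We use the following standard properties; see [St], [BDL1, §§2, 6] and [AGS, Chapters 2, 4].

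* The flow does not increase distances, and it agrees with the smooth Calabi flow when the latter exists. In particular, $\rho_t$ is a trajectory.
* For $0<r<t$, the value $M(x_r)$ is finite and
$$M(x_r)-M(x_t)=\int_r^t|\partial M|^2(x_s)\,ds,\qquad |\partial M|(x)=\sup_{z\ne x}\frac{(M(x)-M(z))^+}{d_2(x,z)}.$$
* For all $z\in\mathcal E^2$,
$$\tfrac12d_2(x_t,z)^2-\tfrac12d_2(x_r,z)^2\le\int_r^t\big(M(z)-M(x_s)\big)\,ds. \tag{8.1}$$

Taking $z=\rho_T$ with $T\to\infty$ in the slope formula gives $|\partial M|\ge\sqrt a$. So $e(t)=M(x_t)+at$ is nonincreasing. By (4.1),
$$e(t)\ge B(x_t)-B(\rho_t)\ge-\sqrt a\,d_2(x_t,\rho_t)\ge-\sqrt a\,d_2(x_0,0).$$
Hence $e(t)$ decreases to a finite limit $e_\infty$.

Apply (8.1) with $t=r+T$ and $z=\rho_T$, and use $M(x_s)\ge e_\infty-as$. This gives
$$e_\infty\le ar+\frac{d_2(x_r,\rho_T)^2-aT^2}{2T}.$$
Letting $T\to\infty$ and using (3.5), we get $e_\infty\le ar+B(x_r)$. Therefore
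$$0\le\widetilde M(x_r)\le e(r)-e_\infty\longrightarrow0 .$$
Theorem A with trivial $\Gamma$ gives $g_r\in\mathrm{Aut}_0(X)$ with $H(x_r^{g_r})\to0$. Lemma 5.2 then gives the $d_1$-convergence. ∎
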